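\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\Delta}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\kk}{\mathbf k}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\dd}{\mathrm d}
\title{Self-similarity and local rigidity of Bers slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
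\begin{abstract}
Let $B_Y\subset\C^n$ be the Bers slice based at a Riemann surface $Y$ of finite
type. We prove that $\partial B_Y$ is asymptotically self-similar about the
fixed points of every pseudo-Anosov mapping class, with a limit shape
independent of $Y$. This answers a question of McMullen. If $n\ge2$ and $Y$ is
not a twice-punctured torus, we also prove that the self-similarity is never
exact: a local biholomorphism that matches two Bers slices near a boundary point
is the linear map induced by a conformal isomorphism of the base surfaces.
\end{abstract}
\maketitle

\section{Introduction}

Fix an oriented surface $S$ of negative Euler characteristic, with genus $g$ and
$m$ punctures, and write $\T$ for its Teichm\"uller space. We assume that
$n=3g-3+m\ge1$. Every $Y\in\T$ determines a Bers embedding
\[
 \beta_Y:\T\longrightarrow B_Y\subset V_Y\cong\C^n,
\]
where $V_Y$ is the space of integrable holomorphic quadratic differentials on the
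mirror image of $Y$. The image $B_Y$ is a bounded domain, called a Bers slice
\cite{Bers}. This paper concerns the local symmetries of $B_Y$ at its boundary.

Several results show that this boundary is irregular. For closed surfaces,
Kim \cite{Kim} proved that $B_Y$ is not convex, and Gupta and Seshadri \cite{GS}
ruled out locally strictly convex points in every bounded realization of $\T$.
For $n\ge2$, Liu, Pu and Wang \cite{LPW} recently ruled out locally convex $C^2$
patches. They turn such a patch into a nontrivial holomorphic family of discs
whose central member runs to infinity, and a rigidity theorem forbids such
families.

Less is known about how different pieces of the boundary compare. Kerckhoff and
Thurston \cite{KT} showed that a change of base point need not extend continuously
to the boundary, while Ohshika \cite{Oh2} showed that it does extend to a natural
quotient. For the once-punctured torus, $\partial B_Y$ is a Jordan curve
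\cite{Min} with a dense set of inward cusps \cite{Mc1,Mi1}.

Let $\psi$ be a pseudo-Anosov mapping class. As $k\to+\infty$, the points
$\beta_Y(\psi^kX)$ converge to a point $p_\psi\in\partial B_Y$ independent of
$X$, the attracting fixed point of $\psi$. McMullen studied this iteration as an
analogue of renormalization and posed the following problem
\cite[Chapter 10, Problem 7]{Mc2}.

\begin{problem}\label{prob}
Is the boundary of a Bers slice self-similar about the fixed points of
pseudo-Anosov mapping classes?
\end{problem}

Komori, Sugawa, Wada and Yamashita \cite{KSWY} gave numerical evidence when
$n=1$, and Miyachi \cite{Mi2} records the statement as a conjecture.
Self-similarity can be exact, meaning that a holomorphic contraction preserves
the germ of $B_Y$. It can also be asymptotic, meaning that successive
magnifications converge; this is the sense tested by the experiments. We begin
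with the exact sense, where we determine all local equivalences.

\begin{theorem}\label{thm:rigid}
Assume that $n\ge2$ and $(g,m)\ne(1,2)$. Let $Y,Y'\in\T$, and let $F:U\to U'$ be
a biholomorphism between connected open subsets of $V_Y$ and $V_{Y'}$ with
\[
 U\cap\partial B_Y\ne\varnothing,\qquad F(U\cap B_Y)=U'\cap B_{Y'}.
\]
Then $F$ is the restriction of the linear map induced by a conformal isomorphism
between the Riemann surfaces $Y$ and $Y'$.
\end{theorem}

\begin{corollary}\label{cor:exact}
Under the same assumptions on $S$, the slice $B_Y$ is not exactly self-similar
at any boundary point. Its germ at any boundary point determines $Y$ up to
conformal isomorphism.
\end{corollary}

In the asymptotic sense, Problem~\ref{prob} has a positive answer for every $S$.

\begin{theorem}\label{thm:asym}
Let $\psi$ be pseudo-Anosov. There are a polynomial automorphism $N$ of $\C^n$
with $N^k\to0$ locally uniformly, and a domain $\Omega\subset\C^n$ biholomorphic
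to $\T$ with $N(\Omega)=\Omega$, that have the following property. For every
$Y\in\T$ there is a holomorphic chart $h:U\to\C^n$ of $V_Y$, with $h(p_\psi)=0$,
such that
\[
 N^{-k}h(U\cap\overline{B_Y})\longrightarrow\overline\Omega,\qquad
 N^{-k}h(U\cap\partial B_Y)\longrightarrow\partial\Omega
\]
in the local Hausdorff sense as $k\to\infty$.
\end{theorem}

The eigenvalues of $\dd N_0$ are the contracting eigenvalues of $\psi$ on the
character variety, taken at the fiber group of the hyperbolic mapping torus.
When they are nonresonant, $N$ is linear. In dimension one no chart is needed.

\begin{corollary}\label{cor:one}
Let $n=1$, and let $\lambda$ be the expanding eigenvalue of $\psi$ at the fiber
group. For a suitable linear identification of $V_Y$ with $\C$, the sets
$\lambda^k(\partial B_Y-p_\psi)$ converge to $\partial\Omega=\lambda\,\partial\Omega$.
\end{corollary}

Theorems~\ref{thm:rigid} and~\ref{thm:asym} are Kleinian counterparts of results
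of Luo \cite{Luo} and Tan Lei \cite{TL} on the Mandelbrot set. For
Theorem~\ref{thm:rigid} we borrow the strategy of \cite{LPW}. If $F$ carried an
orbit of Dehn twists into the thin part of $\T$, it would produce a forbidden
family of discs. Once this is excluded, rescaling along the orbit, in the spirit
of \cite{Kim,GS}, shows that $F$ is asymptotic to a mapping class. The base
surface is then read off from the second term in an expansion of complex lengths.
This argument does not cover $n=1$ or the twice-punctured torus.
Theorem~\ref{thm:asym} does not use disc rigidity. Its proof carries out the
renormalization picture of \cite{Mc2}, using the hyperbolicity of the fixed point
\cite{Kap,BDHP} and the ending lamination theorem \cite{Min,BCM}.

Section~\ref{sec:prelim} recalls disc rigidity and a transversality property of
Bers slices. Theorem~\ref{thm:rigid} and Corollary~\ref{cor:exact} are proved in
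Section~\ref{sec:rigid}. Section~\ref{sec:tools} constructs the rescaling chart,
and Section~\ref{sec:limit} constructs $\Omega$. These are combined in
Section~\ref{sec:asym} to prove Theorem~\ref{thm:asym} and
Corollary~\ref{cor:one}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
\begin{enumerate}
\item The unit disc is $\D$. The Teichm\"uller distance is $d=\frac12\log K$, its
infinitesimal norm is $\|\cdot\|$, and $\mathcal B(X,R)$ is the open ball of radius
$R$ about $X\in\T$.

\item We denote by $\X$ the set of conjugacy classes of Zariski dense
representations $\pi_1S\to\mathrm{PSL}_2(\C)$ with parabolic peripheral elements.
It is a complex manifold of dimension $2n$. The discrete faithful representations
form a closed subset $AH$.

\item The quasi-Fuchsian group with top surface $X$ and bottom surface
$\overline Y$ is $Q(X,Y)\in AH$. A mapping class $\alpha$ acts on $\X$ by
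$\rho\mapsto\rho\circ\alpha_*^{-1}$, and $\alpha Q(X,Y)=Q(\alpha X,\alpha Y)$.

\item The surfaces $Y$ and $\alpha Y$ differ only in their markings. The resulting
linear map $L_\alpha:V_Y\to V_{\alpha Y}$ satisfies
$L_\alpha\circ\beta_Y=\beta_{\alpha Y}\circ\alpha$.
\end{enumerate}

Sets $A_k\subset\C^n$ converge to a closed set $A$ in the \emph{local Hausdorff
sense} if every point of $A$ is a limit of points $a_k\in A_k$, and every
subsequential limit of such points lies in $A$.

\subsection{Rigidity of discs and of automorphisms}

The distance $d$ is proper and equals the Kobayashi distance. For $n\ge2$ the
group $\Aut(\T)$ is discrete, and if also $(g,m)\ne(1,2)$, each of its elements
is induced by a mapping class \cite{Roy,EK}. Any two points of $\T$ lie on a
Teichm\"uller disc. Restricting to these discs, we see that a holomorphic map
$f:\mathcal B(X,R)\to\T$ satisfies
\begin{equation}\label{eq:schwarz}
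 \tanh d(f(X),f(X'))\le\frac{\tanh d(X,X')}{\tanh R},\qquad
 \|\dd f_X\|\le\frac1{\tanh R}.
\end{equation}

The next theorem is due to Tanigawa \cite{Tan}; see also \cite{Ant}. It underlies
the obstruction in \cite[Proposition 2.4]{LPW}.

\begin{theorem}\label{thm:discs}
Let $G:\D\times\D\to\T$ be holomorphic. If $G(0,\cdot)$ is proper, then
$G(s,\cdot)=G(0,\cdot)$ for all $s\in\D$.
\end{theorem}

\subsection{Holonomy and transversality}

A point $b\in V_Y$ defines a projective structure on $\overline Y$. Its holonomy
gives an injective holomorphic map $\hol_Y$ from a neighborhood of
$\overline{B_Y}$ to $\X$, with $\hol_Y\beta_Y(X)=Q(X,Y)$. If $b\in\overline{B_Y}$,
then $\rho=\hol_Y(b)$ lies in $AH$ and the developing map is univalent. Its image
$O_b$ is an invariant component of the domain of discontinuity, with quotient
$\overline Y$. For $b\in\partial B_Y$ it is the only invariant component
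\cite{Bers}.

Fix an $n$-dimensional space $\mathcal M$ of smooth compactly supported Beltrami
differentials on $\overline Y$ that pairs nondegenerately with $V_Y$. Lift a small
$\mu\in\mathcal M$ to $O_b$, extend it by zero, and solve the Beltrami equation.
This deforms $\rho$ holomorphically in $\X$. Let $\kappa:\mathcal M\to T_\rho\X$
be the derivative at $\mu=0$. The following lemma is a form of the classical
decomposition of Eichler cohomology \cite{Kra}.

\begin{lemma}\label{lem:trans}
For $b\in\overline{B_Y}$, the maps $(\dd\hol_Y)_b$ and $\kappa$ are injective, and
their images are complementary in $T_\rho\X$.
\end{lemma}

\begin{proof}
By a dimension count, it suffices to show that
$(\dd\hol_Y)_b(\varphi)=\kappa(\mu)$ forces $\varphi=0$ and $\mu=0$.
Differentiating the developing maps gives a holomorphic vector field $v$ on $O_b$
such that $v'''$ is the lift of $\varphi$. Differentiating the quasiconformal maps
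gives a continuous vector field $w$ on the sphere with $\bar\partial w=\mu$.
The cocycles $\gamma\mapsto v-\rho(\gamma)_*v$ and $\gamma\mapsto w-\rho(\gamma)_*w$
represent the same tangent vector. After we add a M\"obius vector field to $w$,
the field $w-v$ is therefore invariant and descends to $\overline Y$.

At a puncture, normalize the peripheral element to be $z\mapsto z+1$, with the
puncture corresponding to an upper half-plane in $O_b$. High in this half-plane,
$v'''$ decays exponentially and $\mu=0$. So $w-v$ is holomorphic, periodic and
$O(|z|^2)$ there, and hence bounded. Thus the field on $\overline Y$ extends
holomorphically over the punctures and vanishes at them. By Stokes' theorem $\mu$
annihilates $V_Y$, so $\mu=0$. Now $w$ is a M\"obius field, and $w-v$ is a
holomorphic field vanishing at the punctures. Since $\chi(S)<0$, we get $v=w$
and $\varphi=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}

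In this section $n\ge2$, and $X_0\in\T$ is a fixed point. We first build a family
of discs through any surface that has a short curve.

\begin{lemma}\label{lem:family}
Suppose that $X_j\in\T$ carries an essential nonperipheral simple closed curve of
extremal length $1/M_j$, where $M_j\to\infty$. For large $j$ there are holomorphic
maps $\Phi_j:\D\times\D\to\T$ with $\Phi_j(0,0)=X_j$ such that
\[
 \|\partial_s\Phi_j(0,0)\|\ge\tfrac12,\qquad
 \tanh d\bigl(X_j,\Phi_j(0,\zeta)\bigr)\longrightarrow|\zeta|\quad(\zeta\in\D).
\]
\end{lemma}

\begin{proof}
We drop the index $j$. The Jenkins--Strebel differential of the curve presents
$X$, up to a graph, as the cylinder $\{0<\Ima z<M\}/\Z$. Let $C$ be the part where
$1<\Ima z<M-1$. Since $n\ge2$, there is a holomorphic quadratic differential $q$
on $X$ with $\int|q|=1$ whose constant Fourier coefficient vanishes:
\[
 q=\sum_{l\ne0}a_le^{2\pi ilz}\,\dd z^2.
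\]
Let $I_0$ and $I_1$ be the masses of $|q|$ below and above $C$. For $l>0$,
integrating the formula for $a_l$ over $0<\Ima z<\frac12$ gives
$|a_l|\le2e^{\pi l}I_0$. Hence
\[
 \sum_{l>0}\int_C|a_le^{2\pi ilz}|
 \le\sum_{l>0}\frac{|a_l|e^{-2\pi l}}{2\pi l}\le I_0.
\]
In the same way the terms with $l<0$ contribute at most $I_1$. It follows that
$I_0+I_1\ge\frac12$.

Let $\mu_1$ be $\bar q/|q|$ outside $C$ and zero on $C$. Let $\mu_2$ be
$\dd\bar z/\dd z$ on $C$ and zero elsewhere. Define $\Phi(s,\zeta)$ to be the
deformation of $X$ with Beltrami coefficient $s\mu_1+\zeta\mu_2$. Pairing $\mu_1$
with $q$ gives the first estimate.

The surface $\Phi(0,\zeta)$ is obtained by replacing the cylinder with one of
complex height
\[
 \tau(\zeta)=2i+(M-2)\,i\,\frac{1-\zeta}{1+\zeta},
\]
keeping the boundary identifications. It is therefore the point $\tau(\zeta)$ of
the Teichm\"uller disc of the Jenkins--Strebel differential, parametrized by the
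upper half-plane so that $X$ is $iM$. Since
$\tau(\zeta)/M\to i(1-\zeta)/(1+\zeta)$, the second assertion follows.
\end{proof}

\begin{proposition}\label{prop:limit}
Let $f_j$ be biholomorphisms between open subsets of $\T$. Suppose that the domain
of $f_j$ contains $\mathcal B(X_0,R_j)$ and its image contains
$\mathcal B(f_j(X_0),R_j)$, where $R_j\to\infty$. Then there are
$\alpha_j\in\Aut(\T)$ such that $\alpha_j^{-1}f_j\to\id$ locally uniformly.
\end{proposition}

\begin{proof}
Put $X_j=f_j(X_0)$. We claim that the $X_j$ project to a relatively compact subset
of moduli space. If not, Mumford's compactness criterion shows that
Lemma~\ref{lem:family} applies along a subsequence. The maps
$G_j=f_j^{-1}\circ\Phi_j$ are defined on bidiscs that exhaust $\D\times\D$, and
$G_j(0,0)=X_0$. A subsequence converges to a holomorphic map $G:\D\times\D\to\T$.
Applying \eqref{eq:schwarz} to $f_j$ at $X_0$ and to $f_j^{-1}$ at $X_j$, we obtain
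\[
 \|\partial_sG(0,0)\|\ge\tfrac12,\qquad \tanh d(X_0,G(0,\zeta))=|\zeta|.
\]
The central disc is proper and the family is nontrivial. This contradicts
Theorem~\ref{thm:discs} and proves the claim.

Choose mapping classes $\alpha_j$ such that $\alpha_j^{-1}X_j$ is bounded. By
\eqref{eq:schwarz}, the maps $\alpha_j^{-1}f_j$ and their inverses are locally
bounded. Every subsequence thus has a further subsequence along which they converge
to mutually inverse holomorphic self-maps of $\T$. Hence $\alpha_j^{-1}f_j$
approaches $\Aut(\T)$ in the topology of locally uniform convergence, and correcting
each $\alpha_j$ by an automorphism gives the result.
\end{proof}

Now let $P=\{\gamma_1,\dots,\gamma_n\}$ be a pants decomposition of $S$. There is a
unique point $b_P\in\partial B_Y$ at which every $\gamma_j$ is parabolic
\cite{Mas,Ab}. Such points are called \emph{maximal cusps}, and they are dense in
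$\partial B_Y$ \cite{Mc1}. Write $Q(P,Y)=\hol_Y(b_P)$, and define $Q(X,P)$ by
exchanging top and bottom. Near $Q(P,Y)$, let $u_j$ be the square of the complex
length of $\gamma_j$. This is the holomorphic function on $\X$ that vanishes at
$Q(P,Y)$ and satisfies
\[
 \operatorname{tr}^2\rho(\gamma_j)=4\cosh^2\bigl(\sqrt{u_j}/2\bigr).
\]

\begin{lemma}\label{lem:coords}
The functions $u_j\circ\hol_Y$ are local coordinates on $V_Y$ at $b_P$. Every
holomorphic map $\phi:\D\to\overline{B_Y}$ with $\phi(0)=b_P$ is constant.
\end{lemma}

\begin{proof}
Each pants group can be deformed holomorphically so that its boundary traces take
any nearby values. The deformed groups can be glued again, since nontrivial
M\"obius maps with equal squared traces are conjugate, locally holomorphically in
parameters. Thus $u=(u_1,\dots,u_n)$ has a local section and is a submersion.
Quasiconformal deformations preserve parabolics, so $\ker\dd u$ contains the image
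of $\kappa$, and the two are equal by dimension. The first assertion now follows
from Lemma~\ref{lem:trans}.

Groups in $AH$ have no elliptic elements. So $u_j\circ\hol_Y\circ\,\phi$ vanishes
at $0$ and omits small negative values. By the open mapping theorem it vanishes
near $0$. Hence $\phi$ is constant.
\end{proof}

Let $t_j$ be the Dehn twist about $\gamma_j$. For $\kk\in\mathbb N^n$ put
$t^\kk=t_1^{k_1}\cdots t_n^{k_n}$, and write $\kk\to\infty$ if
$\min_jk_j\to\infty$. The convergence of high powers in the next proof is the
phenomenon used by Kerckhoff and Thurston \cite{KT}. For related expansions when
$n=1$, see \cite{Mi1}.

\begin{lemma}\label{lem:twist}
Suppose that $X_\kk\to X_0$ as $\kk\to\infty$, and put $\rho_\kk=Q(t^\kk X_\kk,Y)$.
Then $\rho_\kk\to Q(P,Y)$, and
\begin{equation}\label{eq:expansion}
 u_j(\rho_\kk)=-\frac{4\pi^2r_j(\kk)^2}{\bigl(k_j-s_j+o(1)\bigr)^2},
\end{equation}
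where the $r_j(\kk)$ are bounded positive integers. For fixed $P$ and $X_0$, the
vector $s=s(Y)\in\C^n$ depends only on $Y$, and $Y\mapsto s(Y)$ is injective.
\end{lemma}

\begin{proof}
Put $\sigma_\kk=t^{-\kk}\rho_\kk=Q(X_\kk,t^{-\kk}Y)$. Since Bers slices are
relatively compact, we may pass to a subsequence on which $\rho_\kk\to\rho$ and
$\sigma_\kk\to\sigma$ in $AH$. Choose convergent representatives of the $\rho_\kk$.
We use the fact that if $\tau_i$ and $A_i\tau_iA_i^{-1}$ both converge to discrete
nonelementary representations, then the M\"obius maps $A_i$ converge.

Fix $j$, represent $\gamma_j$ by $\gamma\in\pi_1S$, and let $\Gamma_1,\Gamma_2$ be
the two pants subgroups adjacent along $\gamma$. For a suitable orientation of
$\gamma$, we can represent $t^\kk_*$ by an automorphism that is the identity on
$\Gamma_1$ and conjugation by $\gamma^{k_j}$ on $\Gamma_2$. The fact above, applied
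to $\Gamma_1$, shows that the representatives $\rho_\kk\circ t_*^\kk$ of
$\sigma_\kk$ converge. Applied to $\Gamma_2$, it then shows that
$\rho_\kk(\gamma)^{k_j}$ converges. In particular the translation length of
$\rho_\kk(\gamma)$ tends to zero, so $\rho(\gamma)=\sigma(\gamma)$ is parabolic.
This holds for every $j$. Hence $\rho=Q(P,Y)$ and $\sigma=Q(X_0,P)$, and no
subsequence is needed.

Write $\rho(\gamma)=\exp\xi$ with $\xi$ nilpotent. The limit of
$\rho_\kk(\gamma)^{k_j}$ commutes with $\rho(\gamma)$, so it equals $\exp(s_j\xi)$
for a unique $s_j\in\C$. Thus
\begin{equation}\label{eq:reglue}
 \rho=\sigma\ \text{ on }\Gamma_1,\qquad
 \rho=\exp(-s_j\xi)\,\sigma\exp(s_j\xi)\ \text{ on }\Gamma_2.
\end{equation}
Pants groups have trivial centralizers, so the classes of $\rho$ and $\sigma$
determine $s_j$. Conversely, \eqref{eq:reglue} shows that $\sigma$ and $s$ determine
$\rho$ up to conjugacy on each pair of adjacent pants subgroups. The pants subgroups
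are the vertices of a tree and generate $\pi_1S$. Using trivial centralizers again,
we conclude that $\sigma$ and $s$ determine the class of $\rho$. This class
determines $Y$ through its invariant component.

It remains to prove \eqref{eq:expansion}. Write $\rho_\kk(\gamma)=\exp\xi_\kk$ with
$\xi_\kk\to\xi$. The eigenvalues of $\xi_\kk$ are $\pm\ell/2$, where
$\ell^2=u_j(\rho_\kk)\ne0$. Put $\omega=2\pi i/\ell$. We have
\[
 \exp(v\xi_\kk)=\cosh(v\ell/2)\,I+\frac{\sinh(v\ell/2)}{\ell/2}\,\xi_\kk
 \qquad(v\in\C).
\]
Since $\exp((k_j-s_j)\xi_\kk)$ tends to the identity in $\mathrm{PSL}_2(\C)$, it
follows that
\begin{equation}\label{eq:omega}
 k_j-s_j=r\omega+o(1)
\end{equation}
for integers $r=r_j(\kk)$. These are eventually nonzero, and we choose the sign of
$\ell$ to make them positive.

Suppose that $r\to\infty$ along a subsequence. Then $\Ima\omega\to0$ by
\eqref{eq:omega}, so the lattice $\Z+\omega\Z$ contains nonzero vectors
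$v=a+c\omega\to0$. Here $a\ne0$ because $\omega\to\infty$. The nontrivial elements
$\rho_\kk(\gamma^a)=\exp(v\xi_\kk)$ then tend to the identity. Together with the
image of a fixed element that does not commute with $\gamma$, they violate
J\o rgensen's inequality. So $r$ is bounded, and \eqref{eq:omega} gives
\eqref{eq:expansion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $b_P\in U$ be a maximal cusp. The main step is the following.

\medskip
\noindent\textbf{Claim:} There is a mapping class $\alpha$ with $\alpha Y=Y'$ and
$F(b_P)=L_\alpha b_P$.
\medskip

\noindent\emph{Proof of Claim:}
Put $f_\kk=\beta_{Y'}^{-1}\circ F\circ\beta_Y\circ t^\kk$. By
Lemma~\ref{lem:twist}, $\beta_Y(t^\kk X_0)\to b_P$, and so
$\beta_{Y'}(f_\kk(X_0))\to F(b_P)$. By Lemma~\ref{lem:coords}, no nonconstant disc
in $\overline{B_Y}$ is centered at $b_P$. Applying $F^{-1}$ near the center, we see
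that the same holds for $\overline{B_{Y'}}$ and $F(b_P)$. By Montel's theorem, the
Bers images of arbitrary Teichm\"uller discs centered at $t^\kk X_0$ and at
$f_\kk(X_0)$ therefore converge locally uniformly to the constants $b_P$ and
$F(b_P)$. For each $R$ and all large $\kk$, this gives
\[
 \beta_Y\bigl(\mathcal B(t^\kk X_0,R)\bigr)\subset U,\qquad
 \beta_{Y'}\bigl(\mathcal B(f_\kk(X_0),R)\bigr)\subset U'.
\]
Proposition~\ref{prop:limit} now provides $\alpha_\kk\in\Aut(\T)$ with
\[
 A_\kk:=t^{-\kk}\alpha_\kk^{-1}f_\kk\longrightarrow\id\qquad(\kk\to\infty).
\]
If $\kk'$ is obtained by adding $1$ to $k_j$, then
\[
 t_jA_{\kk'}t_j^{-1}=\bigl(t^{-\kk}\alpha_{\kk'}^{-1}\alpha_\kk t^\kk\bigr)A_\kk.
\]
The automorphism in parentheses tends to the identity. Since $\Aut(\T)$ is
discrete, $\alpha_{\kk'}=\alpha_\kk$ once $\min_jk_j$ is large. So $\alpha_\kk$ is
eventually a single automorphism, induced by a mapping class $\alpha$.

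Put $Z=\alpha^{-1}Y'$ and $\widetilde F=L_{\alpha^{-1}}\circ F$. Then
\[
 \widetilde F\bigl(\beta_Y(t^\kk X_0)\bigr)=\beta_Z(t^\kk X_\kk),\qquad
 X_\kk=A_\kk(X_0)\longrightarrow X_0.
\]
By Lemma~\ref{lem:twist}, $\widetilde F(b_P)$ is the maximal cusp of $B_Z$
associated with $P$. Let $u$ and $u'$ be the coordinates of Lemma~\ref{lem:coords}
at these two cusps. Since $\widetilde F$ is holomorphic in a full neighborhood of
$b_P$, it has the form
\[
 u'_j=\sum_ic_{ji}u_i+O(|u|^2).
\]
We insert \eqref{eq:expansion} on both sides. First take $k_i=k$ and all other
entries of $\kk$ equal to $k^2$. Then $|u_i|$ is comparable to $k^{-2}$, while
$u_j$ and $u_j'$ are $O(k^{-4})$ for $j\ne i$. Hence $c_{ji}=0$ for $j\ne i$.

Next take $\kk=(k,\dots,k)$, along a subsequence on which the integers $r_j$ and
$r_j'$ for the two slices are constant. We obtain
\[
 r_j'^{\,2}\Bigl(\frac1{k^2}+\frac{2s_j(Z)}{k^3}\Bigr)
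 =c_{jj}r_j^2\Bigl(\frac1{k^2}+\frac{2s_j(Y)}{k^3}\Bigr)+o(k^{-3}).
\]
Comparing coefficients gives $s(Z)=s(Y)$. By Lemma~\ref{lem:twist}, $Z=Y$. Hence
$\widetilde F(b_P)=b_P$, which proves the Claim.

\medskip
Only finitely many mapping classes send $Y$ to $Y'$. The union $A$ of the
corresponding sets $\{F=L_\alpha\}$ is a closed analytic subset of $U$. By the
Claim and the density of maximal cusps, $A$ contains $U\cap\partial B_Y$.

Suppose that none of these sets is all of $U$. Then $U\setminus A$ is connected
and dense in $U$. It meets $B_Y$ and misses $\partial B_Y$, so it lies in $B_Y$.
Thus $U\subset\overline{B_Y}$, contrary to Lemma~\ref{lem:coords}. Therefore
$F=L_\alpha$ for some $\alpha$ with $\alpha Y=Y'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exact}]
By Theorem~\ref{thm:rigid}, the biholomorphic germs that fix a boundary point and
preserve the germ of $B_Y$ form a finite group. Such a group contains no
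contraction. The second assertion is immediate from the theorem.
\end{proof}

\section{Analytic tools}\label{sec:tools}

\subsection{Invariant manifolds}

Let $\psi$ be an automorphism of a complex manifold with a hyperbolic fixed point
$a$. Write
\[
 W^\pm=\{x:\psi^{\pm k}x\to a\text{ as }k\to+\infty\}.
\]
These are injectively immersed complex manifolds. The points whose forward orbit
under $\psi^{\pm1}$ stays in a suitable small neighborhood of $a$ form embedded
discs $W^\pm_{\rm loc}$, which are transverse at $a$ \cite[Section 6.2]{KH}.

Suppose that $\dim W^+=n$. The Poincar\'e--Dulac theorem, in the form of
\cite[Appendix]{RR}, gives a polynomial automorphism $N$ of $\C^n$ and a
biholomorphism $E:\C^n\to W^+$ such that
\begin{equation}\label{eq:E}
 E(0)=a,\qquad \psi\circ E=E\circ N,\qquad N^k\to0\ \text{ locally uniformly}.
\end{equation}
One can take $N$ linear if the eigenvalues of $\dd N_0$ are nonresonant, and in
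particular if $n=1$.

\subsection{A chart on a transversal}

Backward iterates of a transversal to $W^-$ approach $W^+$. We need this
convergence for parametrized transversals, with one fixed parametrization.

\begin{proposition}\label{prop:chart}
Let $e$ be a germ of a holomorphic immersion at $0\in\C^n$ that meets $W^-$
transversely at $e(0)$. There is a biholomorphic germ $H$ of $(\C^n,0)$ such that
\[
 E_k:=\psi^{-k}\circ e\circ H\circ N^k\longrightarrow E
\]
locally uniformly on $\C^n$.
\end{proposition}

\begin{proof}
Choose coordinates $(z,w)$ at $a$ in which $E(z)=(z,0)$ and
$W^-_{\rm loc}=\{z=0\}$. By the inclination lemma and the contraction of the graph
transform \cite[Section 6.2]{KH}, for large $k$ the germ $\psi^{-k}\circ e$
parametrizes part of a holomorphic graph $e_k(z)=(z,\varphi_k(z))$ over a fixed
ball, with $\sup|\varphi_k|=O(\theta^k)$ for some $0<\theta<1$. On a fixed smaller
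ball $D_0$,
\[
 \psi^{-1}\circ e_k=e_{k+1}\circ S_k,\qquad S_k(0)=0,\qquad
 S_k=N^{-1}+O(\theta^k).
\]
Choose a connected neighborhood $D\Subset D_0$ of $0$ with $N(D)\Subset D$. Let
$\mathcal H$ be the Banach space of bounded holomorphic maps $D\to\C^n$ that vanish
at $0$. We use Perron's method to find $H_k=\id+f_k$, with $f_k\to0$ in
$\mathcal H$, such that
\begin{equation}\label{eq:conj}
 H_{k+1}=S_k\circ H_k\circ N\qquad(k\ge k_0).
\end{equation}

Put $\mathcal Lf=(\dd N)^{-1}(f\circ N)$. Then \eqref{eq:conj} reads
\[
 f_{k+1}-\mathcal Lf_k=\mathcal R_k(f_k).
\]
Here $\|\mathcal R_k(0)\|=O(\theta^k)$, and by the Cauchy estimates $\mathcal R_k$
has Lipschitz constant $O(\theta^k+\delta)$ on the ball of small radius $\delta$.
The operator $\mathcal L$ is compact because $N(D)\Subset D$. So we can choose
$\eta\in(\theta,1)$ such that the circle of radius $\eta$ misses its spectrum. Let
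$\Pi_1$ and $\Pi_2$ be the spectral projections for the inside and the outside of
this circle. The operator $\mathcal L$ is invertible on the range of $\Pi_2$.

Give sequences $(y_k)_{k\ge k_0}$ in $\mathcal H$ the norm
$\sup_k\eta^{-k}\|y_k\|$. The formula
\[
 (\mathcal Gy)_k=\sum_{i=k_0}^{k-1}\mathcal L^{k-1-i}\Pi_1y_i
 -\sum_{i\ge k}\mathcal L^{k-1-i}\Pi_2y_i
\]
defines an operator whose norm is bounded independently of $k_0$, and
$(\mathcal Gy)_{k+1}-\mathcal L(\mathcal Gy)_k=y_k$. On the unit ball of sequences,
the map $(f_k)\mapsto(\mathcal R_k(f_k))$ has Lipschitz constant $O(\eta^{k_0})$,
and its value at $0$ has norm $O((\theta/\eta)^{k_0})$. For large $k_0$, its
composition with $\mathcal G$ is a contraction of the unit ball. The fixed point
solves \eqref{eq:conj} with $\|f_k\|\le\eta^k$.

For large $k_0$ the germ $H_{k_0}$ is invertible, and we define $H$ by
$E_{k_0}=e_{k_0}\circ H_{k_0}$. By \eqref{eq:conj}, $E_k=e_k\circ H_k$ near $0$ for
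all $k\ge k_0$. For large $k$ both sides are defined on $D$, so $E_k\to E$ on $D$.
The identities $E_k=\psi^{-j}E_{k-j}N^j$ and $E=\psi^{-j}EN^j$ extend the
convergence to every compact subset of $\C^n$.
\end{proof}

\section{The limit slice}\label{sec:limit}

From now on $n\ge1$ and $\psi$ is pseudo-Anosov. Let $\nu^+$ and $\nu^-$ be its
attracting and repelling points in Thurston's compactification of $\T$. They are
uniquely ergodic filling laminations, and $\psi^k\to\nu^+$ uniformly on compact
subsets of the complement of $\nu^-$.

\subsection{End invariants}

The top end invariant of $\rho\in AH$ consists of a multicurve $P$ of accidental
parabolics and, on each component of $S\setminus P$, either a finite-area
conformal structure or a filling ending lamination. The bottom invariant is
defined in the same way, and the two never share an ending lamination. We use the
following known results. Statements (2) and (3) also hold for the bottom.

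\begin{theorem}\label{thm:ends}
Let $X_j,Y_j\in\T$.
\begin{enumerate}
\item \textup{(Double limit theorem \cite{Th}.)} If $Y_j\to\nu^-$ and no
subsequence of $X_j$ tends to $\nu^-$, then $Q(X_j,Y_j)$ has a convergent
subsequence.

\item \textup{(\cite[Theorem 1.1]{BBCM}.)} Suppose that $Q(X_j,Y_j)\to\rho$. Let
$W\subset S$ be an essential subsurface other than an annulus or a pair of pants.
If the projections of $X_j$ to the curve complex of $W$ converge to a filling
lamination of $W$, then that lamination is a top ending lamination of $\rho$.

\item \textup{(\cite{Ab,Oh1}.)} Suppose that $Q(X_j,Y_j)\to\rho$. If the length of
$\partial W$ on $X_j$ tends to zero and $X_j|_W$ converges to a finite-area
structure, then that structure is part of the top end invariant of $\rho$. The
case $W=S$ is allowed.

\item \textup{(Ending lamination theorem \cite{Min,BCM}.)} A point of $AH$ is
determined by its end invariants.
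\end{enumerate}
\end{theorem}

Convergence to $\nu^\pm$ in Thurston's compactification implies convergence of the
projections to the curve complex of $S$. Together with the relative compactness of
Bers slices, Theorem~\ref{thm:ends} therefore shows that $Q$ extends to a
continuous injection
\begin{equation}\label{eq:Q}
 Q:(\T\cup\{\nu^+\})\times(\T\cup\{\nu^-\})\longrightarrow AH;
\end{equation}
compare \cite[Section 6]{LS}. The extension commutes with $\psi$, and
$Q(\cdot,\nu^-)$ is holomorphic on $\T$ as a locally uniform limit of holomorphic
maps. We have $\hol_Y(p_\psi)=Q(\nu^+,Y)$. The point $a=Q(\nu^+,\nu^-)$ is fixed by
$\psi$ and is the fiber group of the mapping torus.

\begin{theorem}[\cite{Kap,BDHP}]\label{thm:hyp}
The map $\dd\psi_a:T_a\X\to T_a\X$ has no eigenvalue of modulus one.
\end{theorem}

For closed $S$ this is the theorem of Kapovich \cite{Kap}. For punctured $S$, the
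characteristic polynomial of $\dd\psi_a$ is the adjoint twisted Alexander
polynomial of the mapping torus, with its peripheral factors removed. B\'enard,
Dubois, Heusener and Porti \cite{BDHP} prove that this polynomial has no zero on
the unit circle.

\subsection{The domain $\Omega$}

We apply Section~\ref{sec:tools} to the action of $\psi$ on $\X$.

\begin{lemma}\label{lem:manifolds}
Both $W^+$ and $W^-$ have dimension $n$, and $\hol_Y$ meets $W^-$ transversely at
$p_\psi$. If $K\subset\T$ does not accumulate at $\nu^-$, then
$Q(K,\nu^-)\subset\psi^{-i}(W^+_{\rm loc})$ for some $i$.
\end{lemma}

\begin{proof}
By \eqref{eq:Q}, $\psi^kQ(X,\nu^-)=Q(\psi^kX,\nu^-)$ tends to $a$ uniformly for
$X\in K$. This proves the last assertion. Since $Q(\cdot,\nu^-)$ is injective and
holomorphic, it also gives $\dim W^+\ge n$.

The deformations that define $\kappa$ at $p_\psi$ are groups $Q(\nu^+,Z)$ with $Z$
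near $Y$. Under $\psi^{-k}$ they tend to $a$ uniformly, so they lie in
$\psi^i(W^-_{\rm loc})$ for some $i$. Thus the image of $\kappa$ is tangent to
$W^-$, and $\dim W^-\ge n$ by Lemma~\ref{lem:trans}. The two dimensions add up to
$2n$, so both equal $n$. The tangent space of $W^-$ is then the image of $\kappa$,
and transversality follows from Lemma~\ref{lem:trans}.
\end{proof}

Let $E$ and $N$ be as in \eqref{eq:E}. By Lemma~\ref{lem:manifolds}, the formula
\[
 \Lambda(X)=E^{-1}\bigl(Q(X,\nu^-)\bigr)
\]
defines an injective holomorphic map $\Lambda:\T\to\C^n$ with
$\Lambda\circ\psi=N\circ\Lambda$. We put $\Omega=\Lambda(\T)$. This is a domain
biholomorphic to $\T$ with $N(\Omega)=\Omega$, and it does not depend on $Y$.

The first half of the next proof follows the usual deduction of the density
theorem from the ending lamination theorem \cite{Oh1,BCM}. The second half is
needed because $W^+$ is only immersed in $\X$.

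\begin{lemma}\label{lem:closure}
If $\rho\in AH$ has bottom ending lamination $\nu^-$, then
$\rho\in E(\overline\Omega)$.
\end{lemma}

\begin{proof}
Let $P$ be the top parabolic multicurve of $\rho$, possibly empty. Choose
$X_j\in\T$ on which the length of $P$ tends to zero, subject to the following
conditions on each component $W$ of $S\setminus P$. If $\rho$ assigns a conformal
structure to $W$, then $X_j|_W$ converges to it. If $\rho$ assigns a lamination to
$W$, then the projections of $X_j$ to the curve complex of $W$ converge to it.
Such points are obtained by slightly opening the nodes of suitable noded surfaces.

No subsequence of $X_j$ tends to $\nu^-$. Indeed, either some fixed curve has
bounded length on $X_j$, or the projections to the curve complex of $S$ converge
to a lamination other than $\nu^-$.

Fix a metric on $\X$. By \eqref{eq:Q}, there are $Y_j\to\nu^-$ such that
$Q(X_j,Y_j)$ is within $1/j$ of $Q(X_j,\nu^-)$. By Theorem~\ref{thm:ends}(1), a
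subsequence of $Q(X_j,Y_j)$ converges. The curves of $P$ are parabolic in the
limit, by Bers' inequality. By (2) and (3), the limit has the same end invariants
as $\rho$, so by (4) it equals $\rho$. Thus $E(\Lambda(X_j))\to\rho$ along this
subsequence.

Finally, Lemma~\ref{lem:manifolds} applied to $K=\{X_j\}$ shows that
$\Lambda(X_j)$ is bounded in $\C^n$. A further subsequence converges to some
$z\in\overline\Omega$, and $E(z)=\rho$.
\end{proof}

\section{Proof of Theorem \ref{thm:asym}}\label{sec:asym}

Fix $Y\in\T$. By Lemmas~\ref{lem:trans} and~\ref{lem:manifolds},
Proposition~\ref{prop:chart} applies to the germ of $\hol_Y$ at $p_\psi$. It gives
a chart $h:U\to\C^n$ with $h(p_\psi)=0$ such that
\[
 E_k=\psi^{-k}\circ\hol_Y\circ\,h^{-1}\circ N^k\longrightarrow E
\]
locally uniformly. Put
\[
 \Omega_k=N^{-k}h(U\cap B_Y),\qquad
 \Lambda_k=N^{-k}\circ h\circ\beta_Y\circ\psi^k.
\]
The map $\Lambda_k$ is a biholomorphism from an open subset of $\T$ onto
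$\Omega_k$. By \eqref{eq:Q}, its domain contains any given compact set once $k$ is
large. On this domain,
\begin{equation}\label{eq:EL}
 E_k(\Lambda_k(X))=Q(X,\psi^{-k}Y).
\end{equation}

\begin{proposition}\label{prop:conv}
The maps $\Lambda_k$ converge to $\Lambda$ locally uniformly on $\T$.
\end{proposition}

\begin{proof}
Let $K\subset\T$ be compact. We first show that $\Lambda_k(K)$ stays bounded. Let
$\mathbb B$ be the closed unit ball of $\C^n$ and put
$C=N^{-1}(\mathbb B)\setminus\operatorname{int}\mathbb B$. This set is compact and
misses $0$, so $a\notin E(C)$. Using $E_i\to E$ and \eqref{eq:Q}, we find a
neighborhood $O$ of $a$ and an integer $i_0$ such that
\[
 E_i(C)\cap O=\varnothing,\qquad Q(\psi^jX,\psi^{-i}Y)\in O
 \qquad(i,j\ge i_0,\ X\in K).
\]
For $X\in K$ and large $k$, set $w_i=N^{-i}h\bigl(\beta_Y(\psi^kX)\bigr)$. Then
\[
 E_i(w_i)=Q(\psi^{k-i}X,\psi^{-i}Y),
\]
so $w_i\notin C$ for $i_0\le i\le k-i_0$. Since $\beta_Y(\psi^kX)\to p_\psi$
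uniformly on $K$, we have $w_{i_0}\in\mathbb B$ for large $k$. As
$w_{i+1}=N^{-1}(w_i)$, induction gives $w_i\in\mathbb B$ throughout this range.
Hence $\Lambda_k(X)=w_k\in N^{-i_0}(\mathbb B)$.

The maps $\Lambda_k$ thus form a normal family. By \eqref{eq:EL}, every limit
$\Lambda'$ satisfies $E\circ\Lambda'=Q(\cdot,\nu^-)$. Since $E$ is injective,
$\Lambda'=\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asym}]
The open sets $N^{-k}h(U)$ eventually contain each compact subset of $\C^n$.
Inside them, the two sets in the theorem coincide with $\overline{\Omega_k}$ and
$\partial\Omega_k$. It therefore suffices to show that
$\overline{\Omega_k}\to\overline\Omega$ and $\partial\Omega_k\to\partial\Omega$.

By Proposition~\ref{prop:conv} and Rouch\'e's theorem, every compact subset of
$\Omega$ lies in $\Omega_k$ for large $k$. In particular, each point of
$\overline\Omega$ is a limit of points of $\Omega_k$.

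Conversely, let $z$ be a subsequential limit of points of $\overline{\Omega_k}$.
We may assume that these points are $\Lambda_k(X_k)\in\Omega_k$. By \eqref{eq:EL},
$Q(X_k,\psi^{-k}Y)\to E(z)$ along the subsequence. Theorem~\ref{thm:ends}(2) shows
that $E(z)$ has bottom ending lamination $\nu^-$. By Lemma~\ref{lem:closure} and
the injectivity of $E$, we get $z\in\overline\Omega$. Hence
$\overline{\Omega_k}\to\overline\Omega$.

These two steps also show that every subsequential limit of points of
$\partial\Omega_k$ lies in $\overline\Omega\setminus\Omega=\partial\Omega$.

It remains to approximate a given $z\in\partial\Omega$ by points of
$\partial\Omega_k$. If this is impossible, some open ball $D$ about $z$ misses
$\partial\Omega_k$ along a subsequence. Choose $X\in\T$ with $\Lambda(X)\in D$.
For large $k$ we have $\Lambda_k(X)\in D\cap\Omega_k$, so $D\subset\Omega_k$ by
connectedness. The holomorphic maps $\Lambda_k^{-1}:D\to\T$ do not increase
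Kobayashi distances. Since $\Lambda_k(X)\to\Lambda(X)\in D$, the points
$\Lambda_k^{-1}(z)$ stay within bounded distance of $X$. A subsequence converges to
some $X'\in\T$, and Proposition~\ref{prop:conv} gives $z=\Lambda(X')\in\Omega$.
This contradicts $z\in\partial\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:one}]
Mapping classes preserve Goldman's symplectic form on $\X$, so the two eigenvalues
of $\dd\psi_a$ are $\lambda$ and $\lambda^{-1}$. Thus $N(z)=\lambda^{-1}z$. Identify
$V_Y$ with $\C$ by means of $\dd h_{p_\psi}$. Then
$\lambda^kh(p_\psi+\lambda^{-k}z)\to z$ locally uniformly, and the assertion follows
from Theorem~\ref{thm:asym}.
\end{proof}

\end{document}
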